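\documentclass[10pt]{amsart}

\usepackage[colorlinks]{hyperref}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mloc}{M_{\mathrm{loc}}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Dloc}{\operatorname{Der}_{\mathrm{loc}}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title[Orthogonality preservers, local multipliers and coronas]{One-parameter groups of orthogonality preservers, local multipliers, and Sakai's corona problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

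\subjclass[2020]{Primary 46L05; 46L57; 47B49, Secondary 46L40; 47B47; 47D03.}

\keywords{C$^*$-algebra, orthogonality preserver, one-parameter group, derivation, local multiplier algebra, corona algebra, properly outer automorphism}


\begin{abstract}
A uniformly continuous one-parameter group of orthogonality preserving operators on a C$^*$-algebra $A$ is generated by a multiplier and a $^*$-derivation. If $A$ is separable, a theorem of Pedersen from 1978 implements the derivation in the local multiplier algebra $\Mloc(A)$, so the group consists of two-sided multiplications. We show that this theorem fails for general C$^*$-algebras, already in density $\aleph_1$, and we determine all possible obstructions. The counterexamples rest on the solution of a problem posed by Sakai in 1971. We prove the following statements:
\begin{enumerate}[$(a)$]
\item On every C$^*$-algebra, the commutator of two derivations is implemented by a local multiplier. The $^*$-derivations modulo those so implemented form a real Banach space with zero Lie bracket;
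\item Every real Banach space arises isometrically in this way from a unital prime C$^*$-algebra $A$ such that $M(J)=A$ for each non-zero ideal $J$. In particular, a local multiplier algebra can have outer derivations;
\item Every non-zero unital C$^*$-algebra is the corona of a simple C$^*$-algebra.
\end{enumerate}
We describe all uniformly continuous groups of orthogonality preservers on the algebras in $(b)$. Some of them contain automorphisms which are properly outer in the sense of Elliott and do not satisfy Kishimoto's condition.
\end{abstract}

\maketitle

\section{Introduction}

The usual aim in a problem on preservers is to express each preserver through the algebraic operations of the underlying algebra. We ask how far this can be done for one-parameter groups of maps preserving orthogonality. Two elements $a,b$ of a C$^*$-algebra $A$ are \emph{orthogonal} when $ab^*=b^*a=0$, and a linear operator is \emph{orthogonality preserving} if it sends orthogonal pairs to orthogonal pairs. The basic examples are the two-sided multiplications $a\mapsto uav$ by unitaries.\smallskip

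Bounded orthogonality preserving operators were described by W. Arendt for $C(K)$-spaces \cite{Arendt}, by M. Wolff for symmetric maps on unital C$^*$-algebras \cite{Wolff}, and by M. Burgos, F.J. Fern\'andez-Polo, J.J. Garc\'es, J. Mart\'inez and A.M. Peralta in general \cite{BFGMP}. Wolff also treated uniformly continuous semigroups of symmetric maps. Garc\'es and Peralta removed his hypotheses, and we need the following part of their results. Here and below $L_a$ and $R_a$ denote left and right multiplication by $a$.

\begin{theorem}\label{t GP}{\rm\cite[Corollary 2.8, Proposition 3.1 and Theorem 3.3]{GP}}
Let $\{T_t:t\geq0\}$ be a uniformly continuous one-parameter semigroup of orthogonality preserving operators on a C$^*$-algebra $A$. Then $T_t=L_{c_t}U_t$, where:
\begin{enumerate}[$(a)$]
\item $c_t$ is a positive invertible central element of the multiplier algebra $M(A)$;
\item $\{U_t:t\geq0\}$ is a uniformly continuous semigroup of surjective linear isometries on $A$ with $U_t^{**}(1)\in M(A)$;
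\item $U_t^{**}=e^{t(D+L_{z_0})}$ for a $^*$-derivation $D$ on $A^{**}$ and some $z_0=-z_0^*\in A^{**}$.
\end{enumerate}
\end{theorem}

Derivations of von Neumann algebras are inner, so each $T_t$ is a two-sided multiplication with coefficients in $A^{**}$. One would like coefficients which multiply $A$, or at least a large ideal of $A$, and the only difficulty lies in the derivation. Multipliers of $A$ suffice when $A$ is simple, by a theorem of S. Sakai \cite{SakII}, and when $A$ is an AW$^*$-algebra, by a theorem of D. Olesen \cite{Ole}. They do not suffice in general (see \cite{AEPT,Tom}). G.K. Pedersen therefore considered the multipliers of all essential ideals, which generate the \emph{local multiplier algebra} $\Mloc(A)$.

\begin{theorem}\label{t Ped}{\rm\cite{Ped78}} Every derivation of a separable C$^*$-algebra $A$ is implemented by an element of $\Mloc(A)$.
\end{theorem}

Two questions about a general C$^*$-algebra $A$ arose from this theorem (see the introduction of \cite{AM06}, and the monograph \cite{AM03} by P. Ara and M. Mathieu).
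\begin{enumerate}[(P1)]
\item Is every derivation of $A$ implemented by an element of $\Mloc(A)$?
\item Is every derivation of $\Mloc(A)$ inner?
\end{enumerate}
Both answers are affirmative for simple C$^*$-algebras, for AW$^*$-algebras and, by work of I. Gogi\'c \cite{Gog}, for algebras all of whose irreducible representations are finite dimensional. D.W.B. Somerset \cite{Som} and Ara and Mathieu \cite{AM11} settled (P2) affirmatively for wide classes of separable algebras. It is also known that derivations always become inner in the injective envelope \cite{HOS}, which contains $\Mloc(A)$. We shall show that (P1) and (P2) both have negative answers. The version of (P2) in which $A$ is assumed separable (cf. \cite{Mat}) is a different problem, and is not treated here.\smallskip

Section \ref{sec comm} contains the part of Pedersen's theorem which needs no separability. Let $\Der(A)$ be the real Banach--Lie algebra of all $^*$-derivations on $A$, and let $\Dloc(A)$ consist of those implemented in $\Mloc(A)$. In Theorem \ref{t comm} we prove that $\Dloc(A)$ is closed and contains all commutators. The obstruction $\Der(A)/\Dloc(A)$ to (P1) is thus a Banach space with zero bracket. The proof uses the spectral subspaces of W. Arveson \cite{Arv}, a classical tool in the study of derivations (cf. \cite{Ole,OP74}).\smallskip

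Section \ref{sec corona} solves another problem from the theory of derivations. Sakai showed in \cite{SakIII} that every finite dimensional C$^*$-algebra is the corona $M(S)/S$ of a simple C$^*$-algebra $S$. He asked whether this holds for every unital C$^*$-algebra, or at least for the commutative or the simple ones. The problem is recorded as open by I. Farah and A. Vignati \cite[\S3]{FV}, and in the survey \cite[\S3]{FGVV}. Theorem \ref{t corona} gives an affirmative answer for all unital C$^*$-algebras, with a split extension.\smallskip

In Section \ref{sec outer} we apply this solution infinitely many times. Given a real Banach space $X$, Theorem \ref{t main} provides a unital prime C$^*$-algebra $A$ with the following properties:
\begin{enumerate}[$(a)$]
\item $M(J)=A$ for every non-zero ideal $J$ of $A$, and hence $\Mloc(A)=A$;
\item $\Der(A)/\Dloc(A)$ is isometrically isomorphic to $X$.
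\end{enumerate}
So the restriction found in Section \ref{sec comm} is the only one, and iterating the local multiplier construction does not help. Counterexamples to (P1) and (P2) exist with density character $\aleph_1$ (Corollary \ref{c aleph}). No axioms beyond ZFC are used.\smallskip

We return to orthogonality preservers in Section \ref{sec groups}. On an arbitrary C$^*$-algebra, any two uniformly continuous groups of these operators commute modulo two-sided multiplications by local multipliers (Corollary \ref{c groups}). On the algebras of Section \ref{sec outer} we list all such groups, and compute their distance to the multiplications by unitaries (Theorem \ref{t groups}). As a by-product, the equivalence between proper outerness and Kishimoto's condition, proved by Olesen and Pedersen for separable C$^*$-algebras \cite{OP82}, fails in general (Remark \ref{r Kishimoto}).

\subsection{Notation and definitions}

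Ideals are closed and two-sided unless otherwise stated, and $\otimes$ is the minimal tensor product. We write $A_{sa}$, $Z(A)$ and $\dens(A)$ for the self-adjoint part, the center and the density character of $A$, and $\sigma(a)$ for the spectrum of $a$. We put $\ad b=L_b-R_b$, and $\Ad u=L_uR_{u^*}$ for a unitary $u$. The \emph{idealizer} of a C$^*$-subalgebra $J$ in a C$^*$-algebra $B$ is the C$^*$-algebra $\{y\in B:yJ+Jy\subseteq J\}$.\smallskip

An ideal is \emph{essential} if it has non-zero intersection with each non-zero ideal. For essential ideals $J\subseteq I$ of $A$, restriction embeds $M(I)$ into $M(J)$, and $\Mloc(A)$ is the C$^*$-inductive limit of this system. Derivations of $A$ are bounded and leave all ideals invariant. Derivations and $^*$-automorphisms extend canonically to $M(A)$ and $\Mloc(A)$ (see \cite{AM03}). Each $\delta\in\Der(A)$ is the restriction of $i\ad h$ for some $h\in A^{**}_{sa}$ (cf. \cite[Theorem 4.1.6]{Sa}). We set
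$$\Dloc(A)=\{\delta\in\Der(A):\delta=i\ad b|_A\hbox{ for some }b\in\Mloc(A)_{sa}\}.$$
Self-adjointness of $b$ is no restriction, since $b$ can be replaced with its real part.\smallskip

The following familiar estimate will be used several times. Let $\pi$ be an irreducible representation of a C$^*$-algebra $I$ on $H$, extended to $M(I)$, and let $y,z\in M(I)$ be normal. Then
\begin{equation}\label{eq basic}
\|(L_y-R_z)|_I\|\geq|\lambda-\mu|\quad\hbox{for all }\lambda\in\sigma(\pi(y)),\ \mu\in\sigma(\pi(z)).
\end{equation}
Indeed, by Kaplansky's density theorem the left-hand side dominates the norm of $L_{\pi(y)}-R_{\pi(z)}$ on $B(H)$. It then suffices to test on rank one operators built from approximate eigenvectors. If $I$ is simple, then $\pi$ is faithful on $M(I)$. In that case \eqref{eq basic} holds for $\lambda\in\sigma(y)$ and $\mu\in\sigma(z)$, and only the scalars in $M(I)$ commute with $I$.

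\section{Commutators of derivations on a C$^*$-algebra}\label{sec comm}

Let $A$ be a C$^*$-algebra and put $\mathcal D=\{y\in A^{**}:[y,A]\subseteq A\}$, a norm closed subspace of $A^{**}$. Fix $h=h^*\in\mathcal D$ and let $\Delta=\ad h$ on $A^{**}$. The automorphisms $e^{it\Delta}=\Ad e^{ith}$ depend norm continuously on $t$. They leave $A$, its ideals and $\mathcal D$ invariant.\smallskip

For $g\in C_c^\infty(\RR)$ write $g(s)=\int\check g(t)e^{its}\,dt$, and define
$$g(\Delta)=\int_\RR\check g(t)\,e^{it\Delta}\,dt.$$
This operator is weak$^*$ continuous, has norm at most $\|\check g\|_1$, and leaves the same subspaces invariant. The \emph{Arveson spectrum} $\Sp(y)$ of $y\in A^{**}$ is the smallest closed set $F$ such that $g(\Delta)y=0$ whenever $\operatorname{supp}g\cap F=\emptyset$. We recall its standard properties (see \cite{Arv} or \cite[Chapter 8]{Ped}). It is a compact subset of $[-\|\Delta\|,\|\Delta\|]$, and it is empty only for $y=0$. We have $g(\Delta)y=y$ if $g=1$ near $\Sp(y)$, and
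$$\Sp(g(\Delta)y)\subseteq\operatorname{supp}g,\qquad \Sp(yz)\subseteq\Sp(y)+\Sp(z).$$

\begin{lemma}\label{l spectral} Suppose that $y\in\mathcal D$, and that $\Sp(y)$ is contained in $(0,\infty)$ or in $(-\infty,0)$. Then $yJ+Jy\subseteq J$ for some essential ideal $J$ of $A$.
\end{lemma}

\begin{proof} Replacing $h$ with $-h$ if necessary, we assume that $\Sp(y)\subseteq[\varepsilon,\infty)$ with $\varepsilon>0$. The set $J=\{a\in A:ya\in A\}$ is a closed right ideal. It is also a left ideal, because $yca=[y,c]a+c\,ya$. For $a\in J$ we have $ay=ya-[y,a]\in A$. Each element of $J$ is a product of two elements of $J$, and therefore $yJ+Jy\subseteq J$.\smallskip

Let $I$ be a non-zero ideal of $A$, and put $r=\sup\bigcup_{a\in I}\Sp(a)\in\RR$. If $g$ is supported in $(r,\infty)$, then $g(\Delta)$ vanishes on $I$, and hence on its weak$^*$ closure $I^{**}$. Thus every element of $I^{**}$ has Arveson spectrum in $(-\infty,r]$. By the definition of $r$, there are $a\in I$ and $g$ supported in $(r-\varepsilon,r+\varepsilon)$ such that $b=g(\Delta)a\in I$ is non-zero. Now $yb\in I^{**}$ and $\Sp(yb)\subseteq(r,\infty)$, which forces $yb=0$. Hence $0\neq b\in I\cap J$.
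\end{proof}

\begin{theorem}\label{t comm} Let $A$ be a C$^*$-algebra. Then the following statements hold:
\begin{enumerate}[$(a)$]
\item $[\delta_1,\delta_2]\in\Dloc(A)$ for all $\delta_1,\delta_2\in\Der(A)$;
\item $\Dloc(A)$ is norm closed in $\Der(A)$.
\end{enumerate}
Consequently, $\Der(A)/\Dloc(A)$ is a real Banach space with zero Lie bracket.
\end{theorem}

\begin{proof} $(a)$ Let $\mathcal M$ be the set of all $y\in A^{**}$ which idealize some essential ideal of $A$. It is a $^*$-subalgebra containing $A$. Regarding such an element as a multiplier gives a contractive $^*$-homomorphism into $\Mloc(A)$ which fixes $A$. It extends to a $^*$-homomorphism $\kappa$ on the norm closure $\overline{\mathcal M}$.\smallskip

Write $\delta_1=i\ad h$ and $\delta_2=i\ad k$ with $h,k\in\mathcal D$ self-adjoint, and let $\Delta=\ad h$. Choose $\psi\in C_c^\infty(\RR)$ equal to $1$ near $[-\|\Delta\|,\|\Delta\|]$, and set $g_\varepsilon(s)=s\psi(s/\varepsilon)$. Integration by parts gives $g_1(\Delta)=\Delta\psi(\Delta)=\Delta$. Since $g_\varepsilon(s)=\varepsilon g_1(s/\varepsilon)$, we also have $\|g_\varepsilon(\Delta)\|\leq\varepsilon\|\check g_1\|_1$.\smallskip

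The function $g_1-g_\varepsilon$ vanishes near zero. It is therefore the sum of two functions $g_+,g_-\in C_c^\infty(\RR)$, supported in $(0,\infty)$ and $(-\infty,0)$, respectively. Lemma \ref{l spectral} applies to $g_\pm(\Delta)k$, and so
$$[h,k]-g_\varepsilon(\Delta)k=g_+(\Delta)k+g_-(\Delta)k\in\mathcal M.$$
Letting $\varepsilon\to0$ we see that $y=i[h,k]$ is a self-adjoint element of $\overline{\mathcal M}$. For $a\in A$ the element $[\delta_1,\delta_2](a)=i[y,a]$ belongs to $A$, and hence equals $\kappa(i[y,a])=i[\kappa(y),a]$.\smallskip

$(b)$ We use a standard localization argument (compare \cite[Chapter 4]{AM03}). Let $I$ be an essential ideal, $b\in M(I)_{sa}$, $d=\|\ad b|_I\|$ and $\eta>0$. For a non-zero ideal $J\subseteq I$, let $b_J\in M(J)$ be the restriction of $b$, and let $m=\max\sigma(b_J)$. The ideal $J'$ generated by $(b_J-m+\eta)_+J$ is non-zero. In each irreducible representation of $J'$ the spectrum of $b$ has its maximum in $(m-\eta,m]$, and it has diameter at most $d$ by \eqref{eq basic}. Thus $\|b_{J'}-m\|\leq d+\eta$.\smallskip

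Take a maximal family of mutually orthogonal non-zero ideals $J_\nu\subseteq I$ for which there are real numbers $|m_\nu|\leq\|b\|$ with $\|b_{J_\nu}-m_\nu\|\leq d+\eta$. By the above, their direct sum is essential. The family $(m_\nu)$ defines a self-adjoint multiplier $z$ of this sum, which commutes with $A$ and satisfies $\|b-z\|\leq d+\eta$.\smallskip

By approximation, each $\delta\in\Dloc(A)$ can be implemented by a self-adjoint local multiplier of norm at most $\|\delta\|+\eta$, for any $\eta>0$. An absolutely convergent series in $\Dloc(A)$ is thus implemented, term by term, by an absolutely convergent series in $\Mloc(A)_{sa}$. Hence $\Dloc(A)$ is complete.
\end{proof}

Every derivation is a complex linear combination of two $^*$-derivations. So the commutator of two arbitrary derivations is also implemented in $\Mloc(A)$.

\section{Simple C$^*$-algebras with a prescribed corona}\label{sec corona}

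In this section $C$ is a fixed non-zero unital C$^*$-algebra. Sakai obtained a one dimensional corona from the algebra $\mathcal L\cap\mathcal L^*$, where $\mathcal L$ is the left kernel of a pure state on a II$_1$ factor \cite{SakIII}. We keep this pattern. The pure state will be replaced with a conditional expectation onto $C$, and the factor with an uncountable tensor product. The first lemma is well known.

\begin{lemma}\label{l embed} There exist a simple unital C$^*$-algebra $D$ with $\dens(D)=\dens(C)$ and a unital embedding $\iota:C\to D$.
\end{lemma}

\begin{proof} Represent $C$ faithfully and unitally on an infinite dimensional Hilbert space $H$. For $\xi\in H$ define $V_\xi:H\to H\otimes H$ by $V_\xi\zeta=\xi\otimes\zeta$. Then $V_\eta^*(c\otimes1)V_\xi=\langle c\xi,\eta\rangle1$. Since $H\cong H\otimes H$, no proper ideal of $B(H\otimes H)$ contains $c\otimes1$ when $c\neq0$. Hence $C$ embeds unitally in a simple quotient $Q$ of $B(H\otimes H)$.\smallskip

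We construct C$^*$-subalgebras $C=D_0\subseteq D_1\subseteq\cdots$ of $Q$ with density $\dens(C)$. Given $D_k$, take a dense set, of size at most $\dens(C)$, of its positive norm one elements. For each $a$ in this set, adjoin finitely many $x_j\in Q$ with $\sum_jx_j^*(a-\frac12)_+x_j=1$. This defines $D_{k+1}$. Let $D$ be the closure of the union. A non-zero ideal of $D$ contains a positive norm one element $b$ of some $D_k$. It then contains $(a-\frac12)_+$ whenever $a\geq0$ and $\|a-b\|<\frac12$, and so it contains $1$.
\end{proof}

Let $E=M_2(D)$, with matrix units $e_{jk}$, and fix a pure state $\omega$ on $E$ with $\omega(e_{11})=1$. Put $P_n=C\otimes E^{\otimes n}$, so that $P_0=C$. Define unital embeddings $\varphi_n:P_n\to P_{n+1}$ by
\begin{equation}\label{eq connecting}
\varphi_n(c\otimes d)=c\otimes d\otimes e_{11}+1\otimes d\otimes\iota(c)e_{22}\qquad(c\in C,\ d\in E^{\otimes n}).
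\end{equation}
The two summands are injective $^*$-homomorphisms with orthogonal ranges. The second one serves to force simplicity, as the point evaluations do in K.R. Goodearl's construction \cite{Goo}. Let $P$ be the inductive limit. The slice maps $\Phi_n=\mathrm{id}\otimes\omega^{\otimes n}:P_n\to C$ satisfy $\Phi_{n+1}\varphi_n=\Phi_n$, so they define a unital completely positive map $\Phi:P\to C$.\smallskip

Next, let $\Gamma$ be a set of cardinality $\aleph_1$. For $\Lambda\subseteq\Gamma$ put $W_\Lambda=\bigotimes_{\gamma\in\Lambda}M_2(\CC)$ and $N_\Lambda=P\otimes W_\Lambda$. Let $\tau$ be the product state on $W_\Gamma$ which takes the $(1,1)$ entry in each factor. We set
$$N=N_\Gamma,\qquad\Psi=\Phi\otimes\tau:N\to C,$$
$$\mathcal L=\{y\in N:\Psi(y^*y)=0\},\qquad S=\mathcal L\cap\mathcal L^*.$$
We identify $C$ with $P_0\otimes1\subseteq N$. Then $\Psi$ is a conditional expectation onto $C$, and in particular a $C$-bimodule map. The set $\mathcal L$ is a closed left ideal, contained in $\ker\Psi$ by the Schwarz inequality. Thus $S$ is a hereditary C$^*$-subalgebra of $N$.

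\begin{lemma}\label{l N} The following statements hold:
\begin{enumerate}[$(a)$]
\item $N$ is simple;
\item $\mathcal L+\mathcal L^*$ is dense in $\ker\Psi$;
\item The idealizer of $S$ in $N$ is $S+C$, and $S\cap C=\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof} $(a)$ Minimal tensor products of simple C$^*$-algebras are simple \cite[Corollary IV.4.21]{Tak}. If $0\neq y\in P_n$, then by \eqref{eq connecting} the element $(1\otimes1\otimes e_{22})\varphi_n(y)$ is non-zero, and it lies in the simple unital subalgebra $1\otimes E^{\otimes(n+1)}$. Therefore $\varphi_n(y)$ generates $P_{n+1}$ as an ideal. A non-zero ideal of $P$ meets some $P_n$ non-trivially, so $P$ is simple. Since $W_\Gamma$ is simple, so is $N$.\smallskip

$(b)$ Put $F_n=E^{\otimes n}\otimes W_\Gamma$. On $P_n\otimes W_\Gamma=C\otimes F_n$ we have $\Psi=\mathrm{id}\otimes\omega_n$, where $\omega_n=\omega^{\otimes n}\otimes\tau$ is a pure state. The kernel of a pure state is the sum of its left kernel and its right kernel \cite[Proposition 3.13.6]{Ped}. Hence the algebraic tensor product $C\odot\ker\omega_n$ is contained in $\mathcal L+\mathcal L^*$.\smallskip

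Given $y\in\ker\Psi$ and $\varepsilon>0$, choose $n$ and $y'\in C\odot F_n$ with $\|y-y'\|<\varepsilon$. Then $\|\Psi(y')\|<\varepsilon$. The element $y'-\Psi(y')\otimes1_{F_n}$ belongs to $C\odot\ker\omega_n$ and is within $2\varepsilon$ of $y$.\smallskip

$(c)$ The bimodule property gives $\mathcal LC\subseteq\mathcal L$, so $C$ idealizes $S$. Also $S\cap C=\{0\}$, because $\Psi$ vanishes on $S$ and fixes $C$. It remains to show that an element $y$ of the idealizer with $\Psi(y)=0$ belongs to $S$.\smallskip

For $l\in\mathcal L$ we have $l^*l\in S$. Hence $y^*l^*ly\in S$, which shows that $ly\in\mathcal L$. Consequently $\Psi(y^*l^*)=\Psi(ly)^*=0$. We also have $\Psi(y^*l)=0$, since $y^*l\in\mathcal L$. By $(b)$ it follows that $\Psi(y^*z)=0$ for all $z\in\ker\Psi$. The choice $z=y$ gives $y\in\mathcal L$. The same argument applies to $y^*$, and thus $y\in S$.
\end{proof}

We show next that $S$ has no multipliers outside $N$. This is the only place where the uncountability of $\Gamma$ is needed. The idea comes from the theorem of H.H. Corson and I. Glicksberg that an uncountable product of compact spaces is the Stone--\v{C}ech compactification of its $\Sigma$-products \cite{Cor,Gli}.

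\begin{lemma}\label{l mult} The algebra $S$ is non-zero and non-unital, and the natural map from its idealizer in $N$ to $M(S)$ is an isomorphism.
\end{lemma}

\begin{proof} Let $p_\gamma\in N$ be the projection $e_{22}$ in the $\gamma$-th copy of $M_2(\CC)$. These projections commute and belong to $S$. We first observe that, for $z\in N$,
\begin{equation}\label{eq faithful}
zp_\gamma=0\hbox{ for infinitely many }\gamma\quad\Longrightarrow\quad z=0.
\end{equation}
Indeed, let $z'\in N_\Lambda$ with $\Lambda$ finite, and choose $\gamma\notin\Lambda$ with $zp_\gamma=0$. Then $\|z'\|=\|z'p_\gamma\|\leq\|z'-z\|$, and $z'$ can be taken arbitrarily close to $z$. By taking adjoints, \eqref{eq faithful} also holds with $p_\gamma z$ in place of $zp_\gamma$. It follows that the natural map is injective. It also follows that a unit of $S$ would equal $1_N$, which is not in $S$.\smallskip

Let $m\in M(S)$. Each $mp_\gamma$ belongs to $N$, and each element of $N$ lies in $N_\Lambda$ for some countable $\Lambda$. By enlarging a countably infinite set countably many times, we obtain a countably infinite $\Lambda\subseteq\Gamma$ such that
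$$mp_\gamma\in N_\Lambda\quad\hbox{for all }\gamma\in\Lambda.$$
Choose $\beta\in\Gamma\setminus\Lambda$ and a state on $W_{\Gamma\setminus\Lambda}$ with value $1$ at $p_\beta$. The associated slice map $\Theta:N\to N_\Lambda$ is an $N_\Lambda$-bimodule map with $\Theta(p_\beta)=1$. Put $y=\Theta(mp_\beta)$. For $\gamma\in\Lambda$ we get
$$yp_\gamma=\Theta(mp_\beta p_\gamma)=\Theta\big((mp_\gamma)p_\beta\big)=mp_\gamma.$$
Let $s\in S$. The element $sm-sy\in N$ satisfies $(sm-sy)p_\gamma=0$ for all $\gamma\in\Lambda$, so $sm=sy$ by \eqref{eq faithful}. In particular $p_\gamma m=p_\gamma y$ for every $\gamma$. Then $p_\gamma(ms-ys)=0$ for every $\gamma$, whence $ms=ys$. Thus $y$ idealizes $S$ and induces $m$.
\end{proof}

We can now answer Sakai's question.

\begin{theorem}\label{t corona} Let $C$ be a non-zero unital C$^*$-algebra. Then there exists a simple C$^*$-algebra $S$ such that $M(S)/S\cong C$. Moreover, $S$ can be chosen so that:
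\begin{enumerate}[$(a)$]
\item The quotient map $M(S)\to C$ has a right inverse which is a unital $^*$-homomorphism;
\item $\dens(M(S))\leq\max\{\aleph_1,\dens(C)\}$.
\end{enumerate}
\end{theorem}

\begin{proof} The algebra $S$ constructed above is simple, being hereditary in the simple algebra $N$. Lemmas \ref{l N} and \ref{l mult} give $M(S)=S+C$ with $S\cap C=\{0\}$. This proves the first assertion and $(a)$. The bound in $(b)$ holds for $N$, by Lemma \ref{l embed} and the choice of $\Gamma$, and $M(S)\subseteq N$.
\end{proof}

\section{Outer derivations on local multiplier algebras}\label{sec outer}

Let $X$ be a real Banach space, and let $\Omega$ be the closed unit ball of $X^*$ with the weak$^*$ topology. The case $X=\RR$ is enough to answer (P1) and (P2). For $n\geq0$ put
$$r_n=2^{-n-2},\qquad\Omega_n=r_n\Omega,\qquad\rho_n=\sum_{k<n}r_k.$$
Thus $\Omega_n=2\Omega_{n+1}$, and $\rho_n$ increases to $\frac12$.\smallskip

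Our algebra will be an inverse limit of extensions by simple algebras. On a simple algebra, an element implementing a derivation is determined up to a scalar. At each step we let this scalar vary over a small range, and we record the variation in the next corona. The ranges are summable, which keeps the derivation bounded. We shall see that multipliers of ideals cannot vary in this way.\smallskip

We define recursively unital inclusions $A_n\subseteq B_n$ of C$^*$-algebras, and real linear maps $h_n:X\to(B_n)_{sa}$, such that
\begin{equation}\label{eq induction}
[h_n(x),A_n]\subseteq A_n,\qquad[h_n(x),h_n(x')]=0,\qquad\|h_n(x)\|\leq\rho_n\|x\|
\end{equation}
for all $x,x'\in X$. Start with $A_0=B_0=\CC$ and $h_0=0$. Given the data at level $n$, regard $B_n$ as the algebra of constant functions in $C(\Omega_n,B_n)$. Let $C_n\subseteq C(\Omega_n,B_n)$ be the C$^*$-algebra generated by $A_n$ and the functions
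$$g_n(x):f\longmapsto h_n(x)+f(x)1\qquad(x\in X).$$
Theorem \ref{t corona} provides a simple C$^*$-algebra $S_{n+1}$ and a surjective $^*$-homomorphism $q_n:M(S_{n+1})\to C_n$ with kernel $S_{n+1}$. It also provides a unital $^*$-homomorphism $j_n$ with $q_nj_n=\mathrm{id}$. Set
$$B_{n+1}=M(S_{n+1}),\qquad A_{n+1}=q_n^{-1}(A_n),\qquad h_{n+1}(x)=j_n(g_n(x)).$$
For $a\in A_{n+1}$ we have
\begin{equation}\label{eq equivariant}
q_n([h_{n+1}(x),a])=[g_n(x),q_n(a)]=[h_n(x),q_n(a)]\in A_n.
\end{equation}
This is the first condition in \eqref{eq induction} at level $n+1$, and the other two are immediate. Note that $S_n\subseteq A_n\subseteq M(S_n)$ for $n\geq1$.\smallskip

We now define the unital C$^*$-algebra
$$A_X=\Big\{(a_n)_{n\geq0}:a_n\in A_n,\ q_n(a_{n+1})=a_n,\ \sup_n\|a_n\|<\infty\Big\}.$$
The coordinate maps $\pi_n:A_X\to A_n$ are surjective, because elements of a quotient C$^*$-algebra lift with the same norm. By \eqref{eq induction} and \eqref{eq equivariant}, the formula
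$$\delta_x\big((a_n)_n\big)=\big(i[h_n(x),a_n]\big)_n$$
defines mutually commuting $^*$-derivations on $A_X$. They depend linearly on $x$, and $\|\delta_x\|\leq\|x\|$.\smallskip

The next lemma is the key property of the construction.

\begin{lemma}\label{l rigid} Let $F\in C_n$. Then the following statements hold:
\begin{enumerate}[$(a)$]
\item If $n\geq1$, the element $q_{n-1}(F(f))(f')\in B_{n-1}$, where $(f,f')\in\Omega_n\times\Omega_{n-1}$, depends only on $f+f'$;
\item If $F$ is constant, then its value belongs to $A_n$.
\end{enumerate}
\end{lemma}

\begin{proof} $(a)$ For a fixed pair $(f,f')$, the map $F\mapsto q_{n-1}(F(f))(f')$ is a $^*$-homomorphism. It sends $a\in A_n$ to $q_{n-1}(a)\in A_{n-1}$, and it sends $g_n(x)$ to $h_{n-1}(x)+(f+f')(x)1$. So two pairs with the same sum give $^*$-homomorphisms which agree on the generators of $C_n$.\smallskip

$(b)$ We argue by induction, the case $n=0$ being trivial. Let $n\geq1$, let $b\in B_n$ be the value of $F$, and put $G=q_{n-1}(b)\in C_{n-1}$. Take $f\in\Omega_{n-1}$, so that $f/2\in\Omega_n$. Applying $(a)$ to the pairs $(0,f)$ and $(f/2,f/2)$ gives $G(f)=G(f/2)$. Applying it to $(0,f/2)$ and $(f/2,0)$ gives $G(f/2)=G(0)$. Thus $G$ is constant. By the induction hypothesis $G\in A_{n-1}$, which means that $b\in A_n$.
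\end{proof}

A C$^*$-subalgebra $A\subseteq A_X$ will be called \emph{ample} if $\pi_n(A)=A_n$ for all $n$. In particular, $A_X$ is ample.

\begin{proposition}\label{p multipliers} Let $J$ be a non-zero ideal of an ample subalgebra $A\subseteq A_X$. Then the following statements hold:
\begin{enumerate}[$(a)$]
\item $S_n\subseteq\pi_n(J)$ for all sufficiently large $n$;
\item If $y\in A_X$ and $yJ=\{0\}$, then $y=0$. In particular, $A$ is prime;
\item The natural map from the idealizer of $J$ in $A_X$ to $M(J)$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof} $(a)$ There is $n_0\geq1$ such that $J_n=\pi_n(J)$ is a non-zero ideal of $A_n$ for all $n\geq n_0$. Since $S_n$ is a simple essential ideal of $A_n$, it is contained in $J_n$.\smallskip

$(b)$ By $(a)$ we have $\pi_n(y)S_n=\{0\}$, and hence $\pi_n(y)=0$, for all $n\geq n_0$.\smallskip

$(c)$ Injectivity follows from $(b)$. Let $m\in M(J)$ and $n\geq n_0$. The multiplier $m$ induces a multiplier of the quotient $J_n$, and $M(J_n)\subseteq M(S_n)$ because $S_n$ is an essential ideal of $J_n$. We thus obtain $m_n\in B_n$ with $\|m_n\|\leq\|m\|$ and
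$$m_n\pi_n(a)=\pi_n(ma),\qquad\pi_n(a)m_n=\pi_n(am)\qquad(a\in J).$$
Apply $q_n$ to the first identity at level $n+1$, and evaluate at $f\in\Omega_n$. This gives
$$q_n(m_{n+1})(f)\,\pi_n(a)=\pi_n(ma)=m_n\pi_n(a)\qquad(a\in J).$$
Since $S_n\subseteq J_n$, the function $q_n(m_{n+1})\in C_n$ is constant with value $m_n$. Lemma \ref{l rigid}$(b)$ shows that $m_n\in A_n$. The bounded sequence $(m_n)_{n\geq n_0}$ therefore determines an element $y\in A_X$, and $ya=ma$, $ay=am$ for all $a\in J$.
\end{proof}

To detect outerness we use characters. For $f\in\Omega$ define $\chi_{n,f}:B_n\to\CC$ by $\chi_{0,f}=\mathrm{id}$ and $\chi_{n+1,f}(b)=\chi_{n,f}\big(q_n(b)(r_nf)\big)$. An induction on $n$ gives
\begin{equation}\label{eq characters}
\chi_{n,f}(h_n(x))=\rho_nf(x),\qquad\chi_{n,f}(\pi_n(a))=\pi_0(a)\qquad(x\in X,\ a\in A_X).
\end{equation}

\begin{proposition}\label{p distance} Let $J$ be a non-zero ideal of an ample subalgebra of $A_X$. Then $\|(\delta_x-i\ad b)|_J\|\geq\|x\|$ for all $x\in X$ and $b\in(A_X)_{sa}$.
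\end{proposition}

\begin{proof} Put $y_n=h_n(x)-\pi_n(b)\in M(S_n)$. By \eqref{eq characters} and the Hahn--Banach theorem, $\sigma(y_n)$ contains the numbers $\pm\rho_n\|x\|-\pi_0(b)$. For large $n$, Proposition \ref{p multipliers}$(a)$ and \eqref{eq basic} yield
$$\|(\delta_x-i\ad b)|_J\|\geq\|\ad y_n|_{S_n}\|\geq2\rho_n\|x\|.$$
It remains to let $n\to\infty$.
\end{proof}

We are ready for the main result of the paper.

\begin{theorem}\label{t main} Let $X$ be a real Banach space. Then $A=A_X$ is a unital prime C$^*$-algebra with the following properties:
\begin{enumerate}[$(a)$]
\item $M(J)=A$ for every non-zero ideal $J$ of $A$. In particular, $\Mloc(A)=A$;
\item Every $\delta\in\Der(A)$ has the form $\delta=\delta_x+i\ad b$, with $b\in A_{sa}$ and a unique $x\in X$;
\item The map $x\mapsto\delta_x+\Dloc(A)$ is a linear isometry from $X$ onto $\Der(A)/\Dloc(A)$.
\end{enumerate}
\end{theorem}

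\begin{proof} Primeness and $(a)$ follow from Proposition \ref{p multipliers}. By $(a)$, Proposition \ref{p distance} and the inequality $\|\delta_x\|\leq\|x\|$, the map in $(c)$ is an isometry. This also gives the uniqueness in $(b)$. Only the existence of the decomposition remains to be proved.\smallskip

Let $\delta\in\Der(A)$ and $n\geq1$. Then $\delta$ induces a $^*$-derivation $d_n$ on $A_n$, which leaves $S_n$ invariant. By Sakai's theorem, every derivation of a simple C$^*$-algebra is implemented by a multiplier \cite{SakII} (see also \cite{OP74}). So there is $k_n\in(B_n)_{sa}$ with $d_n=i\ad k_n$ on $S_n$. The Leibniz rule gives $(d_n(a)-i[k_n,a])S_n=\{0\}$ for $a\in A_n$, and hence $d_n=i\ad k_n$ on all of $A_n$.\smallskip

We have $q_nd_{n+1}=d_nq_n$ on $A_{n+1}$. Hence, for each $f\in\Omega_n$, the element $q_n(k_{n+1})(f)-k_n$ commutes with $A_n$, and is therefore a real scalar. Thus
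\begin{equation}\label{eq phi}
q_n(k_{n+1})(f)=k_n+\phi_n(f)1\qquad(n\geq1,\ f\in\Omega_n),
\end{equation}
where $\phi_n:\Omega_n\to\RR$ is continuous. Adding real scalars successively to $k_2,k_3,\ldots$, we arrange that $\phi_n(0)=0$ for all $n\geq1$.\smallskip

For $n\geq2$ we apply Lemma \ref{l rigid}$(a)$ to $F=q_n(k_{n+1})$. By \eqref{eq phi}, the number
$$\phi_n(f)+\phi_{n-1}(f')\qquad(f\in\Omega_n,\ f'\in\Omega_{n-1})$$
depends only on $f+f'$. Comparing $(f,0)$ with $(0,f)$ shows that each $\phi_n$ is a restriction of $\phi=\phi_1$. For $n=2$, comparing $(f,f')$ with $(0,f+f')$ shows that
$$\phi(f+f')=\phi(f)+\phi(f')\qquad(f,f'\in\Omega_2).$$
Since $\Omega_1=2\Omega_2$, it follows that $\phi(f/2)=\phi(f)/2$ on $\Omega_1$, and then that $\phi$ preserves midpoints. Being continuous and zero at the origin, $\phi$ is the restriction of a linear functional on $X^*$. This functional is weak$^*$ continuous on a ball, hence weak$^*$ continuous by the Krein--\v{S}mulian theorem. So there is $x\in X$ with $\phi_n(f)=f(x)$ for all $n\geq1$ and $f\in\Omega_n$.\smallskip

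Put $b_n=k_n-h_n(x)$ for $n\geq1$. By \eqref{eq phi}, the function $q_n(b_{n+1})$ is constant with value $b_n$. Hence $b_n\in A_n$ by Lemma \ref{l rigid}$(b)$. The derivation $i\ad b_n$ on $A_n$ is induced by $\delta-\delta_x$, so \eqref{eq basic} shows that $\sigma(b_n)$ has diameter at most $\|\delta-\delta_x\|$. As $\sigma(b_1)\subseteq\sigma(b_n)$, the sequence $(b_n)$ is bounded. Together with $b_0=q_0(b_1)$, it defines $b\in A_{sa}$ such that $\delta-\delta_x=i\ad b$.
\end{proof}

Theorems \ref{t comm} and \ref{t main} show that, up to isometric isomorphism, the Lie algebras $\Der(A)/\Dloc(A)$ are precisely the real Banach spaces with zero bracket. We can also see that Theorem \ref{t Ped} fails at the first uncountable cardinal.

\begin{corollary}\label{c aleph} There exist a unital prime C$^*$-algebra $A$ with $\dens(A)=\aleph_1$ and a $^*$-derivation $\delta$ on $A$ which is not implemented in $\Mloc(A)$, nor in any iterated local multiplier algebra of $A$. In particular, $\Mloc(A)$ has an outer derivation.
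\end{corollary}

\begin{proof} Take $X=\RR$ and $x=1$. By Theorem \ref{t corona}$(b)$ and induction, $\dens(B_n)\leq\aleph_1$ for all $n$. Lift to $A_X$ a dense subset of each $A_n$ of size at most $\aleph_1$. Let $A$ be the unital C$^*$-algebra generated by these lifts and their images under all powers of $\delta_x$. Then $A$ is ample and $\delta_x$-invariant, and $\dens(A)\leq\aleph_1$. Put $\delta=\delta_x|_A$.\smallskip

By Proposition \ref{p multipliers}, $A$ is prime, and $\Mloc(A)$ is the closure in $A_X$ of the union of the idealizers of its non-zero ideals. This algebra is again ample, so all the iterates lie in $A_X$ as well. By Proposition \ref{p distance}, no element of $A_X$ implements $\delta$. Finally, $A$ is not separable, by Theorem \ref{t Ped}.
\end{proof}

\section[One-parameter groups]{One-parameter groups of orthogonality preserving operators and local multipliers}\label{sec groups}

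A uniformly continuous one-parameter semigroup on a Banach space has the form $e^{tR}$ with $R$ bounded, and so extends to a group. We begin by restating Theorem \ref{t GP} in terms of the generator $R$.

\begin{proposition}\label{p generators} Let $R$ be a bounded linear operator on a C$^*$-algebra $A$. The following statements are equivalent:
\begin{enumerate}[$(a)$]
\item $e^{tR}$ is orthogonality preserving for all $t\geq0$;
\item $R=L_{z+ib}+\delta$, where $z\in Z(M(A))_{sa}$, $b\in M(A)_{sa}$ and $\delta\in\Der(A)$.
\end{enumerate}
In this case, for each $t\in\RR$ there is an invertible $w_t\in M(A)$ with $e^{tR}=L_{w_t}e^{t\delta}$. Furthermore, if $\delta=i\ad k|_A$ with $k$ self-adjoint in $A^{**}$ or in $\Mloc(A)$, then
\begin{equation}\label{eq group}
e^{tR}(a)=e^{tz}e^{it(b+k)}\,a\,e^{-itk}\qquad(a\in A,\ t\in\RR).
\end{equation}
\end{proposition}

\begin{proof} $(a)\Rightarrow(b)$ We use the notation of Theorem \ref{t GP} with $T_t=e^{tR}$. The element $z_0$ is the norm derivative at zero of $U_t^{**}(1)$, so $z_0=ib$ with $b\in M(A)_{sa}$. Both $D+L_{z_0}$ and $L_{z_0}$ leave $A$ invariant, and hence $\delta=D|_A\in\Der(A)$. The function $c_t=(T_tU_t^{-1})^{**}(1)$ has a right derivative $z\in Z(M(A))_{sa}$ at zero. Differentiating $T_t=L_{c_t}U_t$ gives $(b)$.\smallskip

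$(b)\Rightarrow(a)$ For $k$ as in the statement, $R$ is the restriction of $L_{z+i(b+k)}-R_{ik}$, and $z$ commutes with $b+k$. This proves \eqref{eq group}. We can always take $k\in A^{**}$, and \eqref{eq group} then shows that $e^{tR}$ preserves orthogonality. It also shows that $e^{tR}=L_{w_t}e^{t\delta}$, where $w_t=e^{tz}e^{it(b+k)}e^{-itk}$ is invertible. Finally, $w_t=e^{tR^{**}}(1)$ belongs to $M(A)$, because $R^{**}$ leaves $M(A)$ invariant.
\end{proof}

Let $\mathcal G(A)$ be the group of those bijections of $A$ which have the form $a\mapsto bac$, with $b,c$ invertible in $\Mloc(A)$. If $A$ is separable, Theorem \ref{t Ped} and \eqref{eq group} place every uniformly continuous group of orthogonality preservers inside $\mathcal G(A)$. The following statement holds without separability.

\begin{corollary}\label{c groups} Let $\{T_t\}$ and $\{T'_t\}$ be uniformly continuous one-parameter groups of orthogonality preserving operators on a C$^*$-algebra $A$. Then $T_tT'_sT_{-t}T'_{-s}\in\mathcal G(A)$ for all $s,t\in\RR$.
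\end{corollary}

\begin{proof} Each $^*$-automorphism of $A$ extends to $\Mloc(A)$, and hence normalizes $\mathcal G(A)$. By Proposition \ref{p generators}, it suffices to show that $\alpha\beta\alpha^{-1}\beta^{-1}\in\mathcal G(A)$ when $\alpha=e^{\delta}$ and $\beta=e^{\delta'}$ with $\delta,\delta'\in\Der(A)$. We have
$$\alpha\delta'\alpha^{-1}-\delta'=\Big[\delta,\int_0^1e^{t\delta}\delta'e^{-t\delta}\,dt\Big].$$
By Theorem \ref{t comm}, this equals $i\ad k|_A$ for some $k\in\Mloc(A)_{sa}$. Extend $\delta'$ to $\Mloc(A)$, and write $\delta'=i\ad h$ with $h\in\Mloc(A)^{**}_{sa}$. The unitary $u=e^{i(h+k)}e^{-ih}=e^{\delta'+iL_k}(1)$ lies in $\Mloc(A)$. On $A$ we have $\alpha\beta\alpha^{-1}=e^{\delta'+i\ad k}=\Ad u\circ\beta$, as required.
\end{proof}

On the algebras $A_X$ the groups themselves can be far from $\mathcal G(A_X)$. For $x\in X$ we write $\alpha_x=e^{\delta_x}$.

\begin{theorem}\label{t groups} Let $X$ be a real Banach space and let $A=A_X$. For a family $\{T_t:t\in\RR\}$ of operators on $A$, the following statements are equivalent:
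\begin{enumerate}[$(a)$]
\item $\{T_t\}$ is a uniformly continuous one-parameter group of orthogonality preserving operators;
\item There exist $\lambda\in\RR$, $b,c\in A_{sa}$ and $x\in X$ such that $T_t=e^{\lambda t}\exp\big(t(iL_b+iR_c+\delta_x)\big)$ for all $t\in\RR$.
\end{enumerate}
In this case, for every non-zero ideal $J$ of $A$ and every $t\in\RR$,
\begin{equation}\label{eq sine}
\inf_{u,v}\big\|(e^{-\lambda t}T_t-L_uR_v)|_J\big\|=2\sin\Big(\tfrac12\min\{|t|\,\|x\|,\pi\}\Big),
\end{equation}
where $u,v$ run through the unitaries of $M(J)=\Mloc(A)=A$. If $tx\neq0$, then $T_t$ does not agree on $J$ with any two-sided multiplication by elements of $\Mloc(A)$.
\end{theorem}

\begin{proof} Since $A$ is prime, $Z(A)=\CC1$. The equivalence therefore follows from Proposition \ref{p generators} and Theorem \ref{t main}$(b)$.\smallskip

Let $h=(h_n(x))_n$, an element of the $\ell_\infty$-product of the algebras $B_n$. Then
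$$e^{-\lambda t}T_t(a)=e^{it(b+h)}ae^{it(c-h)}=u_t\,\alpha_{tx}(a)\,v_t,$$
where $u_t=e^{t(iL_b+\delta_x)}(1)$ and $v_t=e^{t(iR_c+\delta_x)}(1)$ are unitaries in $A$. It is thus enough to prove the remaining assertions for $t=1$, with $\alpha_x$ in place of $e^{-\lambda t}T_t$. Put $\theta=\min\{\|x\|,\pi\}$ and $w_n=e^{ih_n(x)}$.\smallskip

Let $u=(u_n)$ and $v=(v_n)$ be unitaries in $A$. For $a\in S_n$ we have
$$\|w_naw_n^*-u_nav_n\|=\|u_n^*w_n\,a-a\,v_nw_n\|.$$
By \eqref{eq characters}, the spectra of $u_n^*w_n$ and $v_nw_n$ contain $\overline{u_0}e^{is}$ and $v_0e^{is}$, respectively, whenever $|s|\leq\rho_n\|x\|$. We apply \eqref{eq basic} and Proposition \ref{p multipliers}$(a)$, and let $n\to\infty$, to obtain
$$\|(\alpha_x-L_uR_v)|_J\|\geq\max_{|s|\leq\|x\|}|e^{is}-u_0v_0|\geq2\sin(\theta/2).$$
For the opposite inequality take $u=v=1$. There is nothing to prove if $\|x\|\geq\pi$. Otherwise $\|h\|\leq\theta/2<\pi/2$, so that $\|e^{ih}-\cos(\theta/2)1\|\leq\sin(\theta/2)$. Hence $\|\alpha_x(a)-a\|=\|[e^{ih},a]\|\leq2\sin(\theta/2)\|a\|$. This proves \eqref{eq sine}.\smallskip

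Suppose finally that $\alpha_x=L_yR_z$ on $J$, with $y,z\in A$. Take $n\geq1$ with $S_n\subseteq\pi_n(J)$, and represent $S_n$ irreducibly on a Hilbert space $H$. The identity $w_naw_n^*=\pi_n(y)a\pi_n(z)$ extends by weak continuity from $S_n$ to $B(H)$. Testing it on rank one operators shows that $w_n^*\pi_n(y)$ is a non-zero scalar. Thus $w_n\in A_n$. By \eqref{eq characters}, the number $e^{i\rho_nf(x)}$ is then independent of $f\in\Omega$, and so $x=0$.
\end{proof}

\begin{remark}\label{r Kishimoto} Following G.A. Elliott \cite{Ell}, a $^*$-automorphism $\alpha$ of a C$^*$-algebra $A$ is \emph{properly outer} if $\|\alpha|_J-\Ad u\|=2$ for every non-zero invariant ideal $J$ and every unitary $u\in M(J)$. It satisfies \emph{Kishimoto's condition} \cite{Kis} if
$$\inf\{\|d\,a\,\alpha(d)\|:d\in D,\ d\geq0,\ \|d\|=1\}=0$$
for every $a\in A$ and every non-zero hereditary C$^*$-subalgebra $D$. For separable $A$ the two properties are equivalent (see \cite[Theorem 6.6 and Lemma 7.1]{OP82}).\smallskip

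Let $A=A_X$ and $r=\|x\|\geq\pi$. By \eqref{eq sine}, $\alpha_x$ is properly outer, although it lies on a uniformly continuous one-parameter group of automorphisms. We check that it does not satisfy Kishimoto's condition.\smallskip

The element $h=(h_n(x)+\frac r2)_n$ implements $\delta_x$, and $0\leq h\leq r=\|\delta_x\|$. Put $\varepsilon=1/(4r)$. By the Russo--Dye theorem there is a unitary $u\in A$ such that $y=u^*hu-h\in A_{sa}$ has norm greater than $r-\varepsilon$. Replacing $u$ with $u^*$ changes $y$ into $-uyu^*$, so we may assume that $(y-r+\varepsilon)_+\neq0$. Let $D$ be the hereditary C$^*$-subalgebra generated by this element, and let $d\in D$ be positive with norm one. Since $h\leq r-y$, we have $dhd\leq\varepsilon d^2$. Therefore
$$\|(e^{ih}-1)d\|^2\leq\|dh^2d\|\leq r\varepsilon=\tfrac14,$$
and so $\|d\,\alpha_x(d)\|=\|de^{ih}d\|\geq\frac12$. Kishimoto's condition thus fails for $a=1$.
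\end{remark}

\begin{thebibliography}{99}

\bibitem{AEPT} C.A. Akemann, G.A. Elliott, G.K. Pedersen, J. Tomiyama, Derivations and multipliers of C$^*$-algebras, \emph{Amer. J. Math.} \textbf{98} (1976), 679--708.

\bibitem{AM03} P. Ara, M. Mathieu, \emph{Local multipliers of C$^*$-algebras}, Springer, London, 2003.

\bibitem{AM06} P. Ara, M. Mathieu, A not so simple local multiplier algebra, \emph{J. Funct. Anal.} \textbf{237} (2006), 721--737.

\bibitem{AM11} P. Ara, M. Mathieu, When is the second local multiplier algebra of a C$^*$-algebra equal to the first?, \emph{Bull. Lond. Math. Soc.} \textbf{43} (2011), 1167--1180.

\bibitem{Arendt} W. Arendt, Spectral properties of Lamperti operators, \emph{Indiana Univ. Math. J.} \textbf{32} (1983), 199--215.

\bibitem{Arv} W. Arveson, On groups of automorphisms of operator algebras, \emph{J. Funct. Anal.} \textbf{15} (1974), 217--243.

\bibitem{BFGMP} M. Burgos, F.J. Fern\'andez-Polo, J.J. Garc\'es, J. Mart\'inez Moreno, A.M. Peralta, Orthogonality preservers in C$^*$-algebras, JB$^*$-algebras and JB$^*$-triples, \emph{J. Math. Anal. Appl.} \textbf{348} (2008), 220--233.

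\bibitem{Cor} H.H. Corson, Normality in subsets of product spaces, \emph{Amer. J. Math.} \textbf{81} (1959), 785--796.

\bibitem{Ell} G.A. Elliott, Some simple C$^*$-algebras constructed as crossed products with discrete outer automorphism groups, \emph{Publ. Res. Inst. Math. Sci.} \textbf{16} (1980), 299--311.

\bibitem{FGVV} I. Farah, S. Ghasemi, A. Vaccaro, A. Vignati, Corona rigidity, arXiv:2201.11618.

\bibitem{FV} I. Farah, A. Vignati, Obstructions to countable saturation in corona algebras, arXiv:2203.09351.

\bibitem{GP} J.J. Garc\'es, A.M. Peralta, One-parameter groups of orthogonality preservers on C$^*$-algebras, arXiv:2004.04155.

\bibitem{Gli} I. Glicksberg, Stone--\v{C}ech compactifications of products, \emph{Trans. Amer. Math. Soc.} \textbf{90} (1959), 369--382.

\bibitem{Gog} I. Gogi\'c, The local multiplier algebra of a C$^*$-algebra with finite dimensional irreducible representations, \emph{J. Math. Anal. Appl.} \textbf{408} (2013), 789--794.

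\bibitem{Goo} K.R. Goodearl, Notes on a class of simple C$^*$-algebras with real rank zero, \emph{Publ. Mat.} \textbf{36} (1992), 637--654.

\bibitem{HOS} M. Hamana, T. Okayasu, K. Sait\^o, Extensions of derivations and automorphisms from C$^*$-algebras to their injective envelopes, \emph{T\^ohoku Math. J.} \textbf{34} (1982), 277--287.

\bibitem{Kis} A. Kishimoto, Outer automorphisms and reduced crossed products of simple C$^*$-algebras, \emph{Comm. Math. Phys.} \textbf{81} (1981), 429--435.

\bibitem{Mat} M. Mathieu, The second local multiplier algebra of a separable C$^*$-algebra, arXiv:1110.6858.

\bibitem{Ole} D. Olesen, Derivations of AW$^*$-algebras are inner, \emph{Pacific J. Math.} \textbf{53} (1974), 555--561.

\bibitem{OP74} D. Olesen, G.K. Pedersen, Derivations of C$^*$-algebras have semi-continuous generators, \emph{Pacific J. Math.} \textbf{53} (1974), 563--572.

\bibitem{OP82} D. Olesen, G.K. Pedersen, Applications of the Connes spectrum to C$^*$-dynamical systems, III, \emph{J. Funct. Anal.} \textbf{45} (1982), 357--390.

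\bibitem{Ped78} G.K. Pedersen, Approximating derivations on ideals of C$^*$-algebras, \emph{Invent. Math.} \textbf{45} (1978), 299--305.

\bibitem{Ped} G.K. Pedersen, \emph{C$^*$-algebras and their automorphism groups}, Academic Press, London, 1979.

\bibitem{Sa} S. Sakai, \emph{C$^*$-algebras and W$^*$-algebras}, Springer, Berlin, 1971.

\bibitem{SakII} S. Sakai, Derivations of simple C$^*$-algebras, II, \emph{Bull. Soc. Math. France} \textbf{99} (1971), 259--263.

\bibitem{SakIII} S. Sakai, Derivations of simple C$^*$-algebras, III, \emph{T\^ohoku Math. J.} \textbf{23} (1971), 559--564.

\bibitem{Som} D.W.B. Somerset, The local multiplier algebra of a C$^*$-algebra, II, \emph{J. Funct. Anal.} \textbf{171} (2000), 308--330.

\bibitem{Tak} M. Takesaki, \emph{Theory of operator algebras I}, Springer, New York, 1979.

\bibitem{Tom} J. Tomiyama, Derivations of C$^*$-algebras which are not determined by multipliers in any quotient algebra, \emph{Proc. Amer. Math. Soc.} \textbf{47} (1975), 265--267.

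\bibitem{Wolff} M. Wolff, Disjointness preserving operators on C$^*$-algebras, \emph{Arch. Math.} \textbf{62} (1994), 248--253.

\end{thebibliography}

\end{document}
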